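\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A dimension gap for Furstenberg measures]{A uniform dimension gap for Furstenberg measures of infinite covolume discrete subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

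\begin{abstract}
Let $\Gamma$ be a discrete Zariski-dense subgroup of infinite covolume in a semisimple Lie group $G$ with Property (T). We show that every Furstenberg measure of $\Gamma$ has Hausdorff dimension at most $\dim G/P-\frac12$, with no symmetry or moment assumption. For all simple $G$, with at most nine exceptions, the bound improves to $\dim G/P-1$. The latter bound is optimal for $\SO(n,2)$, $n\ge4$, even among symmetric random walks of finite support.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected semisimple Lie group with finite center and no compact factors, $P$ is a minimal parabolic subgroup, and $\F=G/P$. Suppose that the support of a probability measure $\mu$ on $G$ generates a subgroup that is dense in the real Zariski topology. Then $\F$ carries exactly one $\mu$-stationary probability measure $\nu$, called the \emph{Furstenberg measure} \cite{GR,GM}.

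Every lattice carries a $\mu$ for which $\nu$ is of Lebesgue class \cite{Fu}. The singularity conjecture of Kaimanovich--Le Prince \cite{KlP} concerns finitely supported $\mu$. It was recently proved for Fuchsian groups by B\'enard \cite{Be2} and Kosenko--Tiozzo \cite{KT}; see Bogachev \cite{Bo} for hyperbolic lattices in higher dimensions.

If $G$ has Property (T) and $\mu$ generates a discrete group of infinite covolume, then $\nu$ is singular whatever the size of the support. Lee--Tiozzo--Van Limbeek \cite{LTvL} proved this for symmetric $\mu$, and Kim--Zimmer \cite{KZ} proved it independently for all $\mu$. These theorems leave open whether $\nu$ can have full dimension. Dimension gaps are known for limit sets in rank one, by Corlette \cite{Co}, and for Anosov groups, by Ledrappier--Lessa \cite{LL}. In general, however, the support of $\nu$ can be all of $\F$, by examples of Dey--Hurtado \cite{DH}.

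We show that the dimension always drops, by an amount that depends only on $G$. Write $\dim\nu$ for the least Hausdorff dimension, in a Riemannian metric, of a Borel set of full $\nu$-measure.

\begin{theorem}\label{thm:main}
Suppose that $G$ has Property (T) and that $\Gamma<G$ is discrete of infinite covolume. Let $\mu$ be any probability measure on $\Gamma$ whose support generates a Zariski-dense subgroup of $G$. Then
\[
\dim\nu\le\dim G/P-c,
\]
where one can take
\begin{enumerate}
\item $c=\frac12$ in all cases;
\item $c=1$ if $G$ is simple and is not locally isomorphic to one of the nine groups
\[
\SL_3(\R),\quad \SL_4(\R),\quad \Sp_{2n}(\R)\ (2\le n\le5),\quad \Sp_4(\C),\quad \SO(4,3),\quad \mathrm G_{2(2)};
\]
\item $c=\frac12\lfloor\frac{n-1}2\rfloor$ if $G=\SL_n(\R)$.
\end{enumerate}
\end{theorem}

The constant in (2) cannot be increased:

\begin{theorem}\label{thm:sharp}
Let $G=\SO^\circ(n,2)$ with $n\ge3$, and let $\eps>0$. There is a symmetric, finitely supported $\mu$ which generates a discrete Zariski-dense subgroup of infinite covolume and satisfies $\dim\nu>\dim G/P-1-\eps$.
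\end{theorem}

Thus for $\SO^\circ(n,2)$, $n\ge4$, the supremum of $\dim\nu$ over all $\Gamma$ and $\mu$ as in Theorem \ref{thm:main} is exactly $2n-3$.

\begin{remark}\mbox{}
\begin{enumerate}
\item Property (T) cannot be dropped. If $\Gamma<\SO^\circ(n,1)$ uniformizes a $\mathbb Z$-cover of a closed manifold, the Lyons--Sullivan discretization \cite{LS} yields a $\nu$ of Lebesgue class.
\item We determine the best constant only for $\SO(n,2)$, $n\ge 4$. For the nine excluded groups our argument gives only $c=\frac12$.
\item Part (1) is a quantitative version of the argument in \cite{KZ}, which combines B\'enard's conical convergence \cite{Be1} with the growth gap of Corlette, Quint and Lee--Oh \cite{Co,Qu,LO}. In higher rank that gap is too small for (2) and (3). We need sharper decay of spherical functions and, for $\SL_n(\R)$ and the symplectic groups, an argument in which Zariski density rules out the most slowly decaying ones.
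\item The idea of starting from $\SO(n,1)$ to obtain large Zariski-dense subgroups of $\SO(n,2)$ is due to Fr\k{a}czyk--Oh \cite{FO}. In Theorem \ref{thm:sharp} the dimension rises from about $n-1$ to about $2n-3$. A similar jump in $\SL_3(\R)$ was found by Li--Pan--Xu \cite{LPX}.
\end{enumerate}
\end{remark}

\section{Preliminaries}

Our statements depend only on the adjoint group, so we assume that $G$ is linear. Fix a Cartan decomposition $G=K\exp(\fa^+)K$ with projection $\kappa\colon G\to\fa^+$, and put $|g|=\|\kappa(g)\|$. Let $2\rho$ be the sum of the positive roots with multiplicities. Let $\tau(v)$ be the largest eigenvalue of $\operatorname{ad}v$. If $G$ is simple, $\tau$ agrees on $\fa^+$ with the highest root $\theta$. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$.

We will use that Furstenberg measures give no mass to proper subvarieties of $\F$. This needs no moment assumption; see \cite{GM,BQ}.

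Let $\varphi_\lambda$, $\lambda\in\fa_\C^*$, be the spherical functions, indexed so that $\varphi_\rho=1$. We always take $\re\lambda$ dominant. The following facts are in \cite{GV}. For real $\lambda$, the value $\varphi_\lambda(g)$ is positive and convex in $\lambda$. For all $\lambda$ and all $v\in\fa^+$,
\begin{equation}\label{eq:sph}
|\varphi_\lambda(\exp v)|\le\varphi_{\re\lambda}(\exp v)\le C_\eps e^{(\re\lambda-\rho)(v)+\eps\|v\|}.
\end{equation}
If $\pi$ is a unitary representation and $E$ is the projection onto its $K$-fixed vectors, then
\begin{equation}\label{eq:spec}
E\pi(g)E=\int\varphi_\lambda(g)\,d\mathsf m(\lambda)
\end{equation}
for a projection-valued measure $\mathsf m$ on the positive definite spherical functions.

For $G$ simple, put $a_t=\exp(t\theta^\vee)$. Let $L$ be its centralizer and $S=[L^\circ,L^\circ]$. Let $N$ and $N^-$ be the subgroups expanded and contracted by $g\mapsto a_tga_{-t}$, and let $Q=LN$. Suppose $\re\lambda(\alpha^\vee)>0$ for every root $\alpha$ of $N$. Then Harish-Chandra's limit formula along $a_t$ reads
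\begin{equation}\label{eq:HC}
\lim_{t\to\infty}e^{t(\rho-\lambda)(\theta^\vee)}\varphi_\lambda(a_t\ell)=\mathbf c_N(\lambda)\,\varphi^S_\lambda(\ell)\qquad(\ell\in S).
\end{equation}
Here $\varphi_\lambda^S$ is the spherical function of $S$ given by the restriction of $\lambda$, and $\mathbf c_N(\lambda)\ne0$ is the Gindikin--Karpelevich product over the roots of $N$.

\begin{definition}
A unitary representation $\pi$ has \emph{rate} $c$ if for every $\eps>0$,
\[
\|E\pi(\exp v)E\|\le C_\eps e^{-(c-\eps)\tau(v)}\qquad(v\in\fa^+).
\]
\end{definition}

In all rate estimates below, $C_\eps$ depends only on the group and on $\eps$. By \cite{CHH}, tempered representations have rate $1$ whenever $\rho\ge\tau$ on $\fa^+$. This applies to $\SL_2(\C)$, $\SL_3(\R)$ and $\Sp_4(\R)$.

\begin{theorem}[Oh \cite{Oh}, Kostant \cite{Ko}]\label{thm:Oh}
Let $G$ be simple with Property (T), and let $\pi$ have no nonzero invariant vectors. Then $\pi$ has rate $\frac12$. If $G$ has rank one, then $\pi$ has rate $1$.
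\end{theorem}

In higher rank this is Oh's bound for the strongly orthogonal system $\{\theta\}$. In rank one, the spherical complementary series ends at $\rho-\theta$ for $\Sp(n,1)$ and at $\rho-3\theta$ for $\mathrm F_{4(-20)}$.

We need two classification theorems. Write $[k]=(\frac{k-1}2,\frac{k-3}2,\dots,-\frac{k-1}2)$.

\begin{theorem}[Vogan \cite{Vo}]\label{thm:Vogan}
A spherical function $\varphi_\lambda$ of $\SL_n(\R)$ is positive definite if and only if, up to order, $\lambda$ is a concatenation of strings $[k]+it$ and pairs $([k]+it+s,\,[k]+it-s)$, where $t\in\R$ and $0<s<\frac12$.
\end{theorem}

Let $\mathbb K$ be $\R$ or $\C$. Restrict an irreducible unitary representation of $\Sp_{2n}(\mathbb K)$ to the unipotent radical $\mathrm{Sym}_n(\mathbb K)$ of the Siegel parabolic. Its spectral measure is carried by symmetric forms of a single rank, called the \emph{rank} of the representation.

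\begin{theorem}[Howe \cite{Ho}, Li \cite{Li}]\label{thm:Howe}
An irreducible unitary representation of $\Sp_{2n}(\mathbb K)$ of rank $r<n$ is the theta lift of an irreducible unitary representation of the orthogonal group of an $r$-dimensional quadratic space. If $\mathbb K=\R$, then $r$ is even. Rank $0$ occurs only for the trivial representation.
\end{theorem}

Finally, the following reduction deals with products.

\begin{lemma}[{\cite[Lemma 3.5]{LTvL}, \cite[Proposition 4.1]{KZ}}]\label{lem:quot}
Let $G$ be adjoint and let $\Gamma<G$ be discrete, Zariski-dense and not a lattice. There is a nontrivial product $G_0$ of simple factors of $G$ such that the projection $\Gamma_0$ of $\Gamma$ to $G_0$ is discrete, and no simple factor of $G_0$ fixes a nonzero vector of $L^2(\Gamma_0\backslash G_0)$.
\end{lemma}

\section{Proof of the main theorem}

We prove a stronger statement, in which one small set serves all random walks on $\Gamma$.

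\begin{theorem}\label{thm:set}
Let $G$, $\Gamma$ and $c$ be as in Theorem \ref{thm:main}. There is a Borel set $\Lambda\subset\F$ of Hausdorff dimension at most $\dim\F-c$ such that $\nu(\Lambda)=1$ for every $\mu$ as in that theorem.
\end{theorem}

\subsection{From decay to dimension}

The covering by ellipsoids in the next proof is familiar from the theory of Anosov groups; see \cite{PSW}.

\begin{proposition}\label{prop:dim}
If $L^2(\Gamma\backslash G)$ has rate $c$, then the conclusion of Theorem \ref{thm:set} holds.
\end{proposition}

\begin{proof}
Identify the open Bruhat cell around $eP$ with the sum of the negative root spaces by the exponential map. Let $B_R$ be the open ball of radius $R$ in it. Write $\gamma=k_\gamma\exp(\kappa(\gamma))l_\gamma$ with $k_\gamma,l_\gamma\in K$, and put
\[
O_R(\gamma)=k_\gamma\exp(\kappa(\gamma))B_R .
\]
Let $\Lambda_R$ be the set of points lying in $O_R(\gamma)$ for infinitely many $\gamma\in\Gamma$, and let $\Lambda=\bigcup_{R\in\mathbb N}\Lambda_R$.

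We first show that $\nu(\Lambda)=1$. The functions $l\mapsto\nu(l^{-1}B_R)$ on $K$ are lower semicontinuous and increase to $1$. So, given $\eps>0$, for some $R$ we have $\nu(\gamma^{-1}O_R(\gamma))>1-\eps$ for all $\gamma$. Let $\mu_j=\frac1j\sum_{i=1}^j\mu^{*i}$. A pointwise limit of a subsequence of the $\mu_j$ is a finite stationary measure on $\Gamma$. It vanishes, for otherwise its largest atoms would form a finite set invariant under an infinite subgroup. Hence for finite $F\subset\Gamma$, stationarity gives
\[
\nu\Big(\bigcup_{\gamma\notin F}O_R(\gamma)\Big)\ge(1-\eps)\,\mu_j(\Gamma\setminus F)\longrightarrow1-\eps .
\]
Thus $\nu(\Lambda_R)\ge1-\eps$.

Now fix $0<c'<c$ and put $W(g)=e^{(c'\tau-2\rho)(\kappa(g))}$. Take a nonzero, nonnegative, bi-$K$-invariant $f_0\in C_c(G)$, and let $f(\Gamma g)=\sum_\gamma f_0(\gamma g)$. With $\pi=L^2(\Gamma\backslash G)$, unfolding gives
\[
\int_GW(g)\langle\pi(g)f,f\rangle\,dg=\sum_\gamma\iint W(x^{-1}\gamma y)f_0(x)f_0(y)\,dx\,dy\asymp\sum_\gamma W(\gamma).
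\]
The left side is finite, since Haar measure has density $O(e^{2\rho})$ in Cartan coordinates. So $\sum_\gamma W(\gamma)<\infty$.

For $v\in\fa^+$, the set $\exp(v)B_R\subset B_R$ is an ellipsoid with semi-axes $Re^{-\alpha(v)}$, where $\alpha$ runs over the positive roots with multiplicity. Let $D=\dim\F$. This ellipsoid is covered by at most $C_Re^{D\tau(v)-2\rho(v)}$ balls of radius $e^{-\tau(v)}$. So the $(D-c')$-dimensional Hausdorff content of $O_R(\gamma)$ is at most $C_R'W(\gamma)$. It follows that $\Lambda_R$ has dimension at most $D-c'$.
\end{proof}

\subsection{Groups for which the rate is always one}

The first lemma can be read off from the Knapp--Speh classification for $\mathrm{SU}(2,2)$ \cite{KS}. We give a direct proof by positivity of Shimura-type operators, in the spirit of Sahi--Zhang \cite{SZ}.

\begin{lemma}\label{lem:42}
Every unitary representation of $\SO^\circ(4,2)$ without nonzero invariant vectors has rate $1$.
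\end{lemma}

\begin{proof}
Here $\rho=(2,1)$ and $\theta=(1,1)$. By \eqref{eq:sph} and \eqref{eq:spec}, it suffices to prove that $\re\lambda_1+\re\lambda_2\le1$ for every nonconstant positive definite $\varphi_\lambda$. The Casimir operator gives $\lambda_1^2+\lambda_2^2<5$. We claim that also
\begin{equation}\label{eq:pos}
(1-\lambda_1^2)(1-\lambda_2^2)\ge0,\qquad \big(1-(\lambda_1+\lambda_2)^2\big)\big(1-(\lambda_1-\lambda_2)^2\big)\ge0 .
\end{equation}

Let $X_{ja}$ be the standard basis of $\mathfrak p=\R^4\otimes\R^2$. In the enveloping algebra put
\[
D_{jk}=X_{j1}X_{k2}-X_{k1}X_{j2},\qquad D=\sum_j(X_{j1}+iX_{j2})^2 .
\]
The elements $\sum_{j<k}D_{jk}^*D_{jk}$ and $D^*D$ are $K$-invariant. So they act on a spherical vector of parameter $\lambda$ by Weyl-invariant polynomials $p_1(\lambda)$ and $p_2(\lambda)$, which are nonnegative at unitary parameters. Their leading terms are the restrictions of the symbols to $\fa$, namely $\lambda_1^2\lambda_2^2$ and $(\lambda_1^2-\lambda_2^2)^2$.

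Densities on the space of isotropic lines realize all parameters with $\lambda_2=1$. The $\SO(4)$-types occurring there are spherical harmonics, while the $D_{jk}$ span $\bigwedge^2\R^4$. So the $D_{jk}$ kill the spherical vector, and $p_1$ vanishes on $\lambda_2=1$.

Densities on the space of isotropic planes realize all parameters with $\lambda_1-\lambda_2=1$. As $\SO(4)$ is transitive on this space, every $\SO(4)$-fixed vector there is $K$-fixed. But $D$ is $\SO(4)$-invariant and has nonzero weight for $\SO(2)$. So $D$ kills the spherical vector, and $p_2$ vanishes on $\lambda_1-\lambda_2=1$. By Weyl invariance, $p_1$ and $p_2$ are the two polynomials in \eqref{eq:pos}.

In particular $\lambda_1^2$ and $\lambda_2^2$ have real sum and real product. There are three cases.
\begin{itemize}
\item If $\lambda_2=\overline{\lambda_1}$, the second inequality in \eqref{eq:pos} gives $\lambda_1+\lambda_2\le1$.
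\item If $\lambda_2$ is imaginary, the first gives $\re\lambda_1\le1$.
\item Otherwise $\lambda_1\ge\lambda_2>0$. If $\lambda_1+\lambda_2>1$, the second inequality gives $\lambda_1\ge\lambda_2+1$, and then the first gives $\lambda_2\ge1$. This contradicts $\lambda_1^2+\lambda_2^2<5$.\qedhere
\end{itemize}
\end{proof}

The lemma also holds for the other linear groups locally isomorphic to $\SO^\circ(4,2)$, because the center acts trivially on the subrepresentation generated by the spherical vectors.

Let $G$ be simple. Call a connected simple subgroup $H$ \emph{adapted} if its Lie algebra $\mathfrak h$ is stable under $\operatorname{ad}\fa$ and the Cartan involution, and meets the root space of $\theta$ nontrivially.

\begin{lemma}\label{lem:res}
If $H$ is adapted and $\pi|_H$ has rate $1$, then so does $\pi$.
\end{lemma}

\begin{proof}
Each $v\in\fa^+$ acts on $\mathfrak h$ as a symmetric derivation. Thus $v=v_1+v_2$, where $v_1\in\mathfrak h\cap\mathfrak p$ and $v_2$ centralizes $\mathfrak h$. The largest eigenvalue of $\operatorname{ad}v_1$ on $\mathfrak h$ is $\theta(v)$. If $f,f'$ are $K$-fixed, then $\pi(\exp v_2)f$ and $f'$ are $(K\cap H)$-fixed. Apply the bound for $H$ to these two vectors.
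\end{proof}

\begin{proposition}\label{prop:rate}
Let $G$ be simple with Property (T), and not locally isomorphic to any $\SL_n(\R)$, $\Sp_{2n}(\R)$ or $\Sp_{2n}(\C)$, or to $\SO(4,3)$ or $\mathrm G_{2(2)}$. Then every $\pi$ without nonzero invariant vectors has rate $1$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:Oh} we may assume that the rank is at least two. By the Howe--Moore theorem, no noncompact closed subgroup fixes a nonzero vector. In each case we find $H$ as in Lemma \ref{lem:res}.

\emph{(a) $\mathfrak g$ is complex, or $\mathfrak{sl}_n(\mathbb H)$, or $\mathfrak e_{6(-26)}$.} Then $\theta$ lies in a subsystem of long roots of type $A_2$, whose root spaces generate a subalgebra containing $\mathfrak{sl}_3(\C)$ with the same roots. This gives a subgroup $\SL_2(\C)\ltimes\C^2$ with $H=\SL_2(\C)$ adapted. Nontrivial characters of $\C^2$ have amenable stabilizers in $H$, so $\pi|_H$ is tempered by Mackey theory.

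\emph{(b) $\mathfrak g$ is $\mathfrak{so}(p,q)$ with $p\ge q+2$, or $\mathfrak{su}(p,q)$, $\mathfrak{sp}(p,q)$, $\mathfrak{so}^*(2n)$, $\mathfrak e_{6(-14)}$, $\mathfrak e_{7(-25)}$.} Take the subsystem of type $B_2=C_2$ on the first two coordinates that contains $\theta$. Its root spaces generate, respectively,
\[
\mathfrak{so}(p-q+2,2),\quad\mathfrak{su}(2,2),\quad\mathfrak{sp}(2,2),\quad\mathfrak{so}(6,2),\quad\mathfrak{so}(8,2),\quad\mathfrak{so}(10,2).
\]
Each contains $\mathfrak{so}(4,2)\cong\mathfrak{su}(2,2)$ with the same split torus and roots. Apply Lemma \ref{lem:42}.

\emph{(c) The remaining groups.} Their restricted root systems are $B_r$ or $D_r$ with $r\ge4$, $E_r$, or $F_4$, with long roots of multiplicity one. So $\mathfrak g$ contains a copy of $\mathfrak{so}(4,4)$ generated by long root spaces. Inside $\SL_4(\R)\ltimes\bigwedge^2\R^4$ we find $H\ltimes(\R^3\oplus\R^{3*})$ with $H=\SL_3(\R)$. The Weyl group is transitive on long roots, so we may take $H$ adapted.

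The spectral measure of $\R^3\oplus\R^{3*}$ is carried by pairs consisting of a nonzero vector and a nonzero covector. The $H$-orbits of such pairs are the level sets of the pairing, and each stabilizer $H_0$ is unipotent or conjugate to $\SL_2(\R)$. In both cases $L^2(H/H_0)$ is tempered; for $\SL_2(\R)$ see \cite{BK}. By Mackey theory $\pi|_H$ is a direct integral of representations induced from such $H_0$. By Herz majorization it is tempered.
\end{proof}

\subsection{An obstruction from Zariski density}

In this subsection $G$ is $\SL_n(\R)$ with $n\ge5$, or $\Sp_{2n}(\mathbb K)$ with $n\ge3$. Then $S$ is $\SL_{n-2}(\R)$ or $\Sp_{2n-2}(\mathbb K)$, and $\mathfrak l$ is the sum of its center and the simple algebra $\mathfrak s$.

These groups have nontrivial representations that decay too slowly for our purpose. The next proposition keeps them out of $L^2(\Gamma\backslash G)$. The closest earlier result that we know excludes an atom at the bottom of the spectrum \cite{EFLO,FL}, whereas we must also exclude continuous spectrum. Step 3 below adapts the density argument of Patterson--Sullivan theory \cite{Su1}.

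\begin{proposition}\label{prop:excl}
Let $\Gamma<G$ be discrete and Zariski-dense, and let $\mathsf m$ be the spectral measure of $\pi=L^2(\Gamma\backslash G)$. Suppose that $\chi>0$ and a Borel set $\Sigma$ of parameters satisfy:
\begin{enumerate}
\item[(i)] for $\mathsf m$-almost every $\lambda\notin\Sigma$, we have $|\varphi_\lambda(a_t\ell)|\le C_\ell\, e^{-(\chi+1/2)t}$ for $\ell\in S$ and $t\ge0$;
\item[(ii)] for $\lambda\in\Sigma$, we have $(\rho-\lambda)(\theta^\vee)=\chi$ and $\re\lambda(\alpha^\vee)\ge\frac12$ for all roots $\alpha$ of $N$, and $\varphi^S_\lambda$ is positive definite and nonconstant.
\end{enumerate}
Then $\mathsf m(\Sigma)=0$.
\end{proposition}

\begin{proof}
Suppose $\mathsf m(\Sigma)\ne0$. We construct a measure $\omega$ on $\Gamma\backslash G$ that is not $S$-invariant, and then show that Zariski density forces it to be $S$-invariant.

\smallskip\noindent\emph{Step 1: the limit measure.}
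The real parts of the $\lambda\in\Sigma$ lie in the compact polytope of dominant forms cut out by the linear conditions in (ii). Apply \eqref{eq:HC} at its vertices. By convexity and (i), $e^{\chi t}\varphi_\lambda(a_t\ell)$ is bounded in $\lambda$ and $t\ge0$ for fixed $\ell\in S$. Hence, strongly,
\begin{equation}\label{eq:A}
e^{\chi t}E\pi(a_t\ell)E\longrightarrow A_\ell:=\int_\Sigma\mathbf c_N(\lambda)\varphi_\lambda^S(\ell)\,d\mathsf m(\lambda).
\end{equation}
By Howe--Moore and dominated convergence, $A_\ell\to0$ strongly as $\ell\to\infty$. The operator $A_e$ is nonzero and preserves nonnegative functions. So $\langle A_e\psi,\psi\rangle>0$ for some nonnegative $K$-invariant $\psi\in C_c(\Gamma\backslash G)$.

Let $f(\Gamma g)=\sum_\gamma e^{-C|\gamma g|}$, with $C$ so large that $f$ is bounded and integrable. This function is positive, continuous and $K$-invariant, and $f(xg)\le e^{C|g|}f(x)$. The measures $\omega_t=e^{\chi t}f(xa_t)\,dx$ are locally uniformly bounded, because $\omega_t(f)$ is bounded. Let $\omega$ be a weak limit point of $\frac1T\int_0^T\omega_t\,dt$. For Borel sets $X$, $x\in N$ and $\ell\in L$, we get
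\begin{equation}\label{eq:omega}
\omega(Xx)=\omega(X),\qquad\omega(Xa_t)=e^{-\chi t}\omega(X),\qquad\omega(X\ell)\le e^{C|\ell|}\omega(X).
\end{equation}
The first identity uses $a_{-t}xa_t\to e$. For $\ell\in S$, \eqref{eq:A} gives $\omega(\pi(\ell^{-1})\psi)=\langle A_\ell f,\psi\rangle$. This is positive at $\ell=e$ and tends to $0$ at infinity. So \emph{$\omega$ is not $S$-invariant}.

We also need a lower bound on growth. Put $h=2\rho(\theta^\vee)-\chi$. Unfolding writes $\langle\pi(a_t)\psi,\psi\rangle$ as a sum over $\gamma\in\Gamma\cap\Omega_0a_t\Omega_0$, for a fixed compact set $\Omega_0$. Each term is $O(e^{-2t\rho(\theta^\vee)})$, since this bounds the volume of $\Omega_1\cap a_t\Omega_1a_{-t}$ for any fixed compact $\Omega_1$. Moreover $G=KQ$, and $a_{-t}qa_t$ is bounded for bounded $q\in Q$. So for some compact $\Omega$ and all large $t$,
\begin{equation}\label{eq:count}
\#\Gamma_t\gtrsim e^{ht},\qquad\text{where }\Gamma_t=\Gamma\cap Ka_t\Omega^{-1}.
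\end{equation}

\smallskip\noindent\emph{Step 2: disintegration.}
Lift $\omega$ to $G$ and disintegrate it over $G/Q$. The conditional measures satisfy \eqref{eq:omega}. So they have positive continuous densities with respect to left Haar measure on the fibers. We obtain a measure $\sigma$ on $G/Q$ and a density $F$, defined on $\sigma$-almost every fiber, with
\[
F(gx)=F(g),\qquad F(ga_t)=e^{ht}F(g),\qquad F(g\ell)\le e^{C'|\ell|}F(g)\qquad(x\in N,\ \ell\in L).
\]
Normalize $F$ to be $1$ on a Borel section $G/Q\to K$. Then $F\asymp1$ on compact sets, and $\sigma$ is finite and nonzero. Since $\omega$ is $\Gamma$-invariant, on a $\Gamma$-invariant conull set the ratio $F(g)/F(\gamma g)$ depends only on $gQ$, and
\begin{equation}\label{eq:conf}
\sigma(\gamma X)=\int_X\frac{F(g)}{F(\gamma g)}\,d\sigma(gQ).
\end{equation}

Let $\mathcal L$ be the space of positive functions $\phi$ on $L$ with $\phi(e)=1$ and $\phi(\ell\ell')\le e^{C'|\ell'|}\phi(\ell)$. It is compact and metrizable for locally uniform convergence. The group $Q$ acts continuously on it, through $L$, by $(\phi\cdot\ell)(\ell')=\phi(\ell\ell')/\phi(\ell)$. Define $\Phi(g)\in\mathcal L$ by $\Phi(g)(\ell)=F(g\ell)/F(g)$. Then
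\[
\Phi(\gamma g)=\Phi(g)=\Phi(ga_t),\qquad\Phi(gq)=\Phi(g)\cdot q\qquad(\gamma\in\Gamma,\ q\in Q).
\]

\smallskip\noindent\emph{Step 3: there are $g\in G$ and $\phi_0\in\mathcal L$ such that $\Phi(gu)=\phi_0$ for $\sigma$-almost every point $guQ$, $u\in N^-$.}
Fix a compact set $B\subset N^-$; implied constants in this step may depend on $B$. Write $\gamma\in\Gamma_t$ as $k_\gamma a_tg_\gamma^{-1}$ with $g_\gamma\in\Omega$, and put $O_\gamma=\gamma g_\gamma BQ\subset G/Q$. For $u\in B$,
\begin{equation}\label{eq:shadow}
\gamma g_\gamma u=k_\gamma(a_tua_{-t})a_t .
\end{equation}
So \eqref{eq:conf} gives $\sigma(\gamma X)\asymp e^{-ht}\sigma(X)$ for $X\subset g_\gamma BQ$. Also, if $kQ\in O_\gamma$ with $k\in K$, then $k_\gamma a_tua_{-t}=kq$ for some $u\in B$ and a bounded $q\in Q$. In that case $\gamma^{-1}ka_t$ is bounded. By discreteness, the sets $O_\gamma$, $\gamma\in\Gamma_t$, overlap with multiplicity bounded independently of $t$.

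Let $\eps>0$. By Lusin's theorem and $Q$-equivariance, $\Phi$ is continuous on the preimage of a compact set $Y\subset G/Q$ whose complement has measure less than $\eps$. By bounded overlap and \eqref{eq:count}, for every large $t$ some $\gamma\in\Gamma_t$ has $\sigma(O_\gamma\setminus Y)\lesssim\eps e^{-ht}$. Hence $\sigma(g_\gamma BQ\setminus\gamma^{-1}Y)\lesssim\eps$. By \eqref{eq:shadow}, $\Phi(g_\gamma u)=\Phi(k_\gamma a_tua_{-t})$. By uniform continuity, for large $t$ these values are within $\eps$ of each other, as long as $u\in B$ and $g_\gamma uQ\in\gamma^{-1}Y$.

Apply this to balls $B_j$ exhausting $N^-$. We find $g_j\in\Omega$ and $\phi_j\in\mathcal L$ with
\[
\sigma\{g_juQ:\ u\in B_j,\ d(\Phi(g_ju),\phi_j)>2^{-j}\}<2^{-j}.
\]
Pass to a subsequence along which $g_j\to g$ and $\phi_j\to\phi_0$. For $u\in N^-$ and large $j$, we can write $gu=g_ju_jq_j$ with $u_j\to u$ in $N^-$ and $q_j\to e$ in $Q$. By Borel--Cantelli, for almost every $guQ$ we have $\Phi(gu)=\Phi(g_ju_j)\cdot q_j\to\phi_0$.

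\smallskip\noindent\emph{Step 4: $\omega$ is $S$-invariant.}
Conjugating $\Gamma$, we may assume $g=e$. Let $H$ be the stabilizer of $\phi_0$ in $L$, a closed subgroup. Let $p\colon N^-LN\to L$ be the projection. By Step 3, the $\Gamma$-invariance of $\Phi$ and the quasi-invariance of $\sigma$,
\begin{equation}\label{eq:hol}
p(\gamma u)\in H\qquad\text{whenever }\gamma\in\Gamma,\ u\in N^-,\ \gamma u\in N^-LN,
\end{equation}
for almost every $uQ$. By continuity this holds for every $uQ$ in the support of $\sigma$.

Let $Z$ be a minimal closed $\Gamma$-invariant subset of that support. It is Zariski-dense in the irreducible variety $G/Q$. So is each nonempty relatively open subset of $Z$, since finitely many of its translates cover $Z$. Fix $u_0\in N^-$ with $u_0Q\in Z$. The elements $p(\gamma u_0)$ are Zariski-dense in $L$. Hence the Lie algebra of $H$ is an ideal of $\mathfrak l$.

Suppose that this ideal does not contain $\mathfrak s$. Then $H^\circ$ centralizes $\mathfrak s$. Consider the rational map $R(x)=\operatorname{Ad}p(x)|_{\mathfrak s}$ on $G$. If $\gamma u_0\in N^-LN$, then \eqref{eq:hol} gives $R(\gamma u)=R(\gamma u_0)$ for all $u$ near $u_0$ with $uQ\in Z$. By Zariski density, first in $u$ and then in $\gamma$, we get $R(xu)=R(x)$ for $x\in G$ and $u\in N^-$, wherever both sides are defined. Now take
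\[
x=\begin{pmatrix}1&1\\0&1\end{pmatrix}\in N,\qquad u=\begin{pmatrix}1&0\\1&1\end{pmatrix}\in N^-
\]
in the copy of $\SL_2$ attached to the root $e_1-e_2$. Then $p(x)=e$, while $p(xu)=\operatorname{diag}(2,\frac12)$ acts nontrivially on $\mathfrak s$. This is a contradiction.

So $S\subset H$. As $S$ is normal in $L$, it fixes $\Phi(y)$ for all $y$ in almost every fiber over $N^-Q$. The $\Gamma$-translates of this cell cover $G/Q$, so the same is true over all of $G/Q$. An $S$-fixed element of $\mathcal L$ restricts to a positive character of $S$, hence to $1$. Thus $F$ is right $S$-invariant. So is left Haar measure on $Q$, and therefore so is $\omega$. This contradicts Step 1.
\end{proof}

\begin{corollary}\label{cor:SLSp}
Let $\Gamma<G$ be discrete, Zariski-dense and not a lattice.
\begin{enumerate}
\item If $G=\SL_n(\R)$, $n\ge5$, then $L^2(\Gamma\backslash G)$ has rate $\frac12\lfloor\frac{n-1}2\rfloor$.
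\item If $G=\Sp_{2n}(\R)$, $n\ge6$, or $G=\Sp_{2n}(\C)$, $n\ge3$, then $L^2(\Gamma\backslash G)$ has rate $1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $\Gamma$ is not a lattice, $\mathsf m$ gives no mass to the trivial representation.

(1) Let $m=\lfloor n/2\rfloor$, and recall $\rho=[n]$. In Theorem \ref{thm:Vogan}, the coordinates in a pair have real parts less than $m/2$ in absolute value. Suppose that unpaired strings of length at least $m+2$ occur with positive spectral measure. Let $k\le n-1$ be the largest such length, and let $\Sigma$ be the set of unitary parameters containing a string of length $k$. Put $\chi=n-k$.

For almost every $\lambda\notin\Sigma$, all $|\re\lambda_i|$ are at most $(k-2)/2$. So \eqref{eq:sph} gives (i). For $\lambda\in\Sigma$, the ends of the long string are $\lambda_1$ and $\lambda_n$. Thus $\lambda_1-\lambda_n=k-1$, and the other $|\re\lambda_i|$ are at most $(k-2)/2$. Deleting the two ends leaves a nontrivial unitary parameter of $S$. This gives (ii), and Proposition \ref{prop:excl} yields a contradiction.

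So, almost surely, strings have length at most $m+1$ and $|\re\lambda_i|\le m/2$ for all $i$. Write
\[
(\rho-\re\lambda)(v)=\sum_jc_j(v_j-v_{j+1}),\qquad c_j=\frac{j(n-j)}2-\sum_{i\le j}\re\lambda_i=c_{n-j}.
\]
By \eqref{eq:sph} it suffices to show that $c_j\ge\frac12(n-m-1)=\frac12\lfloor\frac{n-1}2\rfloor$ for $1\le j\le m$. For $j\le n-m-1$ this follows from $c_j\ge\frac12j(n-m-j)$. The remaining case is $j=m=n/2$. The mean of $|\re\lambda_i|$ over each string or pair is at most $(m+1)/4$. Hence $c_m\ge\frac12m^2-\frac14m(m+1)\ge\frac12(m-1)$.

(2) Let $(d,r)=(2,4)$ if $\mathbb K=\R$ and $(d,r)=(1,2)$ if $\mathbb K=\C$, so that $n\ge d+r$. We first check, following \cite{Ho}, that an irreducible representation of rank at least $r$ has rate $1$.

The group $H=\Sp_{2d}(\mathbb K)$ on the first $d$ coordinates is adapted. It normalizes a two-step nilpotent subgroup with center $\mathrm{Sym}_r(\mathbb K)$, placed on the next $r$ coordinates, and quotient $\mathbb K^{2d}\otimes\mathbb K^r$. The spectral measure class of $\mathrm{Sym}_n(\mathbb K)$ is $\mathrm{GL}_n(\mathbb K)$-invariant. So by Fubini, that of $\mathrm{Sym}_r(\mathbb K)$ is carried by nondegenerate forms. By the Stone--von Neumann theorem, the restriction to $H$ is a direct integral of tensor products, each having as a factor a Weil representation on $L^2(\mathbb K^d\otimes\mathbb K^r)$. On Schwartz vectors this factor has coefficients $O(e^{-2(v_1+\dots+v_d)})$, so it is tempered \cite{CHH}. Hence the restriction to $H$ is tempered, and Lemma \ref{lem:res} applies.

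Let $\Sigma$ be the set of nontrivial spherical unitary parameters of rank less than $r$. By what we just proved, (i) holds with $\chi=1$. We describe $\Sigma$ using Theorem \ref{thm:Howe}.

If $\mathbb K=\C$, then $\Sigma$ consists of the even Weil representation. Its parameter is $(2n-1,\dots,3,1)$, while $\rho=(2n,\dots,4,2)$.

If $\mathbb K=\R$, the rank is $2$. Lifts from definite forms are nontrivial highest or lowest weight modules, and are not spherical. The spherical lifts from $\mathrm O(1,1)$ lie in the unitary degenerate principal series on $\mathbb P(\R^{2n})$. Their parameters are $(n-1,\dots,1,is)$ with $s\in\R$, while $\rho=(n,\dots,1)$.

In both cases, deleting the first coordinate gives a parameter of the same kind for $S$, and (ii) holds. Therefore $\mathsf m(\Sigma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:set}]
We may assume that $\Gamma$ is Zariski-dense. For (1), pass to the adjoint group and take $G_0$, $\Gamma_0$ as in Lemma \ref{lem:quot}. For $\pi=L^2(\Gamma_0\backslash G_0)$, the operator $E\pi(\exp v)E$ is the product of the corresponding operators for the simple factors. So $\pi$ has rate $\frac12$ by Theorem \ref{thm:Oh}. Write $\F=\F_0\times\F_1$, where $\F_0$ is the boundary of $G_0$, and let $\Lambda_0\subset\F_0$ be given by Proposition \ref{prop:dim}. Furstenberg measures project to Furstenberg measures, so $\Lambda=\Lambda_0\times\F_1$ works.

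Part (3) for $n=3,4$ is contained in (1). The rest of (2) and (3) follows from Propositions \ref{prop:dim} and \ref{prop:rate} and Corollary \ref{cor:SLSp}.
\end{proof}

\section{Optimality for $\SO(n,2)$}

Let $G=\SO^\circ(n,2)$, $n\ge3$, preserve the form $b$ with matrix $\operatorname{diag}(1,\dots,1,-1,-1)$ in the basis $e_1,\dots,e_{n+2}$. Let $\E$ be the space of isotropic lines. Two lines $x,y\in\E$ are \emph{transverse} if $b(x,y)\ne0$. The boundary $\F$ consists of the isotropic flags $(x,\Pi)$ and has dimension $2n-2$. Its fiber $S_y$ over $y\in\E$ is the $(n-2)$-sphere of isotropic lines in the Lorentzian space $y^\perp/y$.

An element $g$ induces a map $g_y\colon y^\perp/y\to(gy)^\perp/gy$, and hence a conformal map $S_y\to S_{gy}$. Using Euclidean norms, for $\zeta=[z]\in S_y$ put
\[
I(g,y)=\|g_y\|\,\frac{\|y\|}{\|gy\|},\qquad J(g,\zeta)=\frac{\|z\|}{\|g_yz\|}.
\]
Then $I$ is the norm of the derivative of $g$ on $\E$, and $J$ is the conformal factor on the fiber. In particular $I$ is submultiplicative and $J$ is a cocycle. Also $\max_{S_y}J(g,\cdot)=\|g_y\|$.

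\subsection{A lower bound for the dimension}

\begin{lemma}\label{lem:frost}
Let $\mu$ be symmetric and finitely supported, and let it generate a Zariski-dense group $\Gamma$. Let $Z\subset\E$ be a $\Gamma$-orbit and $s_1,s_2>0$. Suppose that for each $(i,j)\in\{(1,0),(0,1),(1,1)\}$,
\begin{equation}\label{eq:contr}
\sup_{x,y\in Z,\ \zeta\in S_y}\ \sum_g\mu(g)\,I(g,x)^{is_1}J(g,\zeta)^{js_2}<1 .
\end{equation}
Then $\dim\nu\ge s_1+s_2$.
\end{lemma}

\begin{proof}
For $\xi=(x',\Pi)$ with $x'$ transverse to $y$, let $\pr_y\xi\in S_y$ be the image of the line $\Pi\cap y^\perp$. This map is smooth and equivariant in $(y,\xi)$, and is defined $\nu$-almost everywhere. For $x,y\in Z$ and $\zeta\in S_y$, put
\[
M(x,\zeta,r_1,r_2)=\nu\{\xi:\ d(x',x)<r_1,\ d(\pr_y\xi,\zeta)<r_2\}.
\]
As $\nu$ vanishes on proper subvarieties, compactness shows that $M\to0$ uniformly as $\min(r_1,r_2)\to0$.

We prove that $M\lesssim W:=r_1^{is_1}r_2^{js_2}$ for the three pairs $(i,j)$ in turn. A radius with exponent zero is set to $\infty$ and ignored. Choose $\beta>1$ and $\vartheta<1$ such that the suprema in \eqref{eq:contr} are at most $\vartheta$ when $I,J$ are replaced by $\beta I,\beta J$. By stationarity, symmetry and finiteness of the support, there is $r_0>0$ such that
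\begin{equation}\label{eq:rec}
M(x,\zeta,r_1,r_2)\le\sum_g\mu(g)\,M\big(gx,g\zeta,\beta I(g,x)r_1,\beta J(g,\zeta)r_2\big)
\end{equation}
whenever the radii are at most $r_0$. If some radius exceeds $r_0$, then $M\le CW$ for a constant $C$. This is trivial for the first two pairs, and for the third it follows from the bounds for the first two.

Fix $\eta>0$, let $A=\sup M/(W+\eta)<\infty$, and suppose $A>C$. Along a maximizing sequence the radii are eventually at most $r_0$. There \eqref{eq:rec} gives $M\le A(\vartheta W+\eta)$. This forces $W\to0$, so $M\to0$ and $A=0$, a contradiction. Letting $\eta\to0$ gives $M\le CW$.

By uniqueness of the stationary measure, $\nu$ is supported over $\overline Z$. Since $Z$ spans $\R^{n+2}$, every point of $\E$ is uniformly transverse to one of finitely many $y\in Z$. So a small ball of radius $r$ centered in the support of $\nu$ has measure at most $M(x,\zeta,C'r,C'r)$ for suitable $x$ and $\zeta$. This is $O(r^{s_1+s_2})$, and the mass distribution principle finishes the proof.
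\end{proof}

\subsection{The construction}

For $0\le t\le T$, let $a(T,t)$ be the product of the boosts by $T$ in the plane $\langle e_1,e_{n+1}\rangle$ and by $t$ in the plane $\langle e_2,e_{n+2}\rangle$. Let $x^\pm=[e_1\pm e_{n+1}]$. On $S_{x^+}$ the function $J_t=J(a(T,t),\cdot)$ does not depend on $T$, and $J_0=1$.

Every $y$ transverse to $x^-$ equals $ux^+$ for a unique $u$ in the unipotent radical of the stabilizer of $x^-$. For $\zeta\in S_y$ put $\bar\zeta=u^{-1}\zeta\in S_{x^+}$. Let $a=a(T,t)$, and let $y$ range over a compact set transverse to $x^-$. Writing $au=(aua^{-1})a$ with $aua^{-1}=e+O(e^{t-T})$, we get, uniformly in $T$ and $t$,
\begin{equation}\label{eq:prox}
\|ay\|\asymp e^T\|y\|,\qquad d(ay,x^+)\lesssim e^{t-T},\qquad J(a,\zeta)\asymp J_t(\bar\zeta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix $n-2<s_1<n-1$ and $0<s_2<n-2$. It suffices to construct $\mu$ with $\dim\nu\ge s_1+s_2$.

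\smallskip\noindent\emph{Step 1: a large subgroup of $\SO(n,1)$.}
Let $\SO^\circ(n,1)$ be the subgroup fixing $e_{n+2}$. Its boundary sphere lies in $\E$, and distinct points of this sphere are transverse. Take a torsion-free convex cocompact subgroup $\Delta<\SO^\circ(n,1)$ of infinite covolume, with critical exponent $h>s_1$.

To obtain one, cut a closed hyperbolic $n$-manifold along a nonseparating totally geodesic hypersurface \cite{Mi}, and glue $k$ copies in a row. The result is the convex core of a manifold whose bottom of the spectrum is $O(k^{-2})$. For large $k$ this number equals $h(n-1-h)$ with $h>\frac{n-1}2$, by \cite{Su2}. So $h\to n-1$.

Let $o\in\mathbb H^n$ be the base point, and now write $|\delta|=d(o,\delta o)$. Fix $p_0$ in the domain of discontinuity of $\Delta$ in the sphere. Write $\delta\in\Delta$ as $k\,a(|\delta|,0)k'$ with $k,k'\in\SO(n)$. The points $kx^+$ and $k'^{-1}x^-$ accumulate only on the limit set, which is transverse to $p_0$. So \eqref{eq:prox} applies near $p_0$ to all but finitely many $\delta$. Consequently, for a small compact neighborhood $U$ of $p_0$ in $\E$:
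\begin{itemize}
\item the compact set $Y=\overline{\bigcup_{\delta\ne e}\delta U}$ is transverse to $U$;
\item $\|\delta y\|\asymp e^{|\delta|}\|y\|$ and $J(\delta,\zeta)\asymp1$ for $\delta\in\Delta$, $y\in U$ and $\zeta\in S_y$.
\end{itemize}
By the cocycle identities, there is $C_0$ such that for $\delta,\delta_0\in\Delta$, $y\in\delta_0U$ and $\zeta\in S_y$,
\begin{equation}\label{eq:delta}
J(\delta,\zeta)\le C_0,\qquad I(\delta,y)\le C_0\,e^{|\delta_0|-|\delta\delta_0|}.
\end{equation}

Let $\mu_R$ be the uniform measure on $\Delta_R=\{\delta:|\delta|\le R\}$. Recall that $\#\Delta_R\asymp e^{hR}$ \cite{Su1}. Let $|u|\le R$. If $\delta\in\Delta_R$ and $|\delta\delta_0|-|\delta_0|\le u$, then $\delta^{-1}o$ lies in $B(o,R)\cap B(\delta_0o,|\delta_0|+u)$. By hyperbolicity, this intersection lies in a ball of radius $(R+u)/2+O(1)$ centered on $[o,\delta_0o]$. The center is within bounded distance of $\Delta o$. So these $\delta$ have $\mu_R$-measure $O(e^{-h(R-u)/2})$. Summing over unit steps in $u$ gives
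\begin{equation}\label{eq:epsR}
\eps_R:=\sup_{y\in\Delta U}\sum_\delta\mu_R(\delta)I(\delta,y)^{s_1}\lesssim R\big(e^{-s_1R}+e^{-(h-s_1)R}\big)\longrightarrow0 .
\end{equation}

\smallskip\noindent\emph{Step 2: involutions that act on the fibers.}
The element $w=\operatorname{diag}(1,\dots,1,-1,-1)\in K$ conjugates $a(T,t)$ to its inverse and exchanges $x^\pm$. So for $k_j\in K$ the elements
\[
g_j=k_j^{-1}\,w\,a(T,t)\,k_j\qquad(1\le j\le q)
\]
are involutions. We will choose the $k_j$ so that $p_j=k_j^{-1}x^-$ lies in the interior of $U$. Then \eqref{eq:prox} gives $J(g_j,\zeta)\le C_1J_t(\overline{k_j\zeta})$ for $\zeta$ over $Y$, where $C_1$ depends only on $\Delta$ and $U$. Put $\eta=\frac12(C_0^2C_1)^{-s_2}$.

For the round probability measure on $S_{x^+}$ we have $\int J_t^{n-2}=1$, and $J_t\to0$ almost everywhere as $t\to\infty$. Since $s_2<n-2$, we can fix $t>0$ with $\int J_t^{s_2}<\eta$. The subgroup $\SO(n-1)$ fixing $x^\pm$ is transitive on $S_{x^+}$ and commutes with $\zeta\mapsto\bar\zeta$. Approximate its Haar measure by the uniform measure on elements $m_1,\dots,m_q$. Take $k_j=m_jk_0$, where $k_0\in K$ sends $p_0$ to $x^-$. For a good enough approximation,
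\begin{equation}\label{eq:avg}
\frac1q\sum_jJ_t(\overline{k_j\zeta})^{s_2}<\eta\qquad\text{for all $\zeta$ over $Y$}.
\end{equation}
This is an open condition on the $k_j$, and it does not involve $T$. Perturb the $k_j$ so that $p_0,\dots,p_q$ become pairwise transverse. Choose pairwise transverse compact neighborhoods $U_i\subset U$ of these points; they are in particular disjoint. By \eqref{eq:prox}, we can fix $T$ so large that $g_j$ maps $Y\cup\bigcup_{i\ne j}U_i$ into $U_j$ for $1\le j\le q$.

Let $\Gamma=\langle\Delta,g_1,\dots,g_q\rangle$. By ping-pong, every nontrivial reduced word maps $U_0$ into $\Delta U\setminus U_0$. So $\Gamma$ is discrete and $Z=\Gamma p_0$ lies in $\Delta U$. Also $\Gamma$ does not act ergodically on $\E$, so it is not a lattice.

As $h>n-2$, the group $\Delta$ is Zariski-dense in $\SO(n,1)$. The subalgebra $\mathfrak{so}(n,1)$ is maximal in $\mathfrak g$. It is not normalized by $g_1$, which has two singular values greater than $1$. Hence $\Gamma$ is Zariski-dense in $G$.

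\smallskip\noindent\emph{Step 3: the random walk.}
Let $\mu'$ be the uniform measure on $\{g_1,\dots,g_q\}$ and put $\mu=\mu_R*\mu'*\mu_R$. This measure is symmetric and finitely supported, and it generates $\Gamma$ for large $R$. We check \eqref{eq:contr} as $R\to\infty$, with all other choices fixed.

By \eqref{eq:delta}, $J(\delta_1g_j\delta_2,\zeta)$ is bounded over $Z$ independently of $R$. So the suprema for $(1,0)$ and $(1,1)$ are $O(\eps_R^2)$, and they tend to $0$ by \eqref{eq:epsR}. For $y\in Z$ we have $\delta_2y\in Y$ for all but one $\delta_2\in\Delta$. So by \eqref{eq:delta} and \eqref{eq:avg}, the supremum for $(0,1)$ is at most
\[
(C_0^2C_1)^{s_2}\eta+O(1/\#\Delta_R)=\tfrac12+o(1).
\]
For large $R$, Lemma \ref{lem:frost} gives $\dim\nu\ge s_1+s_2$.
\end{proof}

\end{document}
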